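\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\TS}{\mathcal{T}}
\newcommand{\Lang}{\mathcal{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fix}{\mathit{Fix}}
\newcommand{\Pos}{\mathit{Pos}}
\newcommand{\NLL}{\mathsf{NSPACE}(\log^2 n)}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\EXPSPACE}{\mathsf{EXPSPACE}}

\title{Counting Witnesses for Hyperproperty Verification:\\
The Exact Complexity of Boundedly Ambiguous B\"uchi Inclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Model checking a $\forall^*\exists^*$ HyperLTL formula is an inclusion problem for B\"uchi automata. The complete methods for it, complementation and games with prophecy variables, pay at least one exponential for the quantifier alternation. We determine the exact cost when every choice of universal traces has a bounded number of witnesses. For every fixed $d\ge1$, universality, equivalence, and inclusion of $d$-ambiguous B\"uchi automata are complete for $\NLL$. For $d=1$, this settles a long-standing question on unambiguous automata. As a consequence, the combined complexity of $\forall^*\exists^*$ model checking with few witnesses drops from $\EXPSPACE$ to $\PSPACE$, the complexity of LTL. Shortest counterexamples have worst-case length $n^{\Theta(d\log n)}$. Finally, when the ambiguity may be exponential, comparing the numbers of accepting runs of two automata is $\PSPACE$-hard, although it takes polynomial time on finite words.
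\end{abstract}

\begin{IEEEkeywords}
Hyperproperties, HyperLTL, Unambiguous B\"uchi Automata, Language Inclusion, Space Complexity
\end{IEEEkeywords}

\section{Introduction}

Many security requirements compare several executions of a system. Such hyperproperties \cite{CS} can be written in HyperLTL \cite{HyperLTL}, where an LTL formula is preceded by quantifiers over traces. For a system with a public output $o$ and a secret input $h$, generalized non-interference reads
\[
\forall\pi.\forall\pi'.\exists\pi''.\ \Box(o_\pi\leftrightarrow o_{\pi''})\land\Box(h_{\pi'}\leftrightarrow h_{\pi''}).
\]
The execution $\pi''$ is a \emph{witness}: it explains the observation on $\pi$ by the secret on $\pi'$.

Finding witnesses is expensive. Without quantifier alternation, model checking is $\mathsf{NL}$-complete in the system and $\PSPACE$-complete in the formula. For $\forall^*\exists^*$ formulas, these bounds rise to $\PSPACE$ and $\EXPSPACE$ \cite{FRS,Rabe}. A cheaper method builds the witness step by step in a game \cite{Coenen}, but fails if the witness depends on the future. Beutner and Finkbeiner \cite{BF} proved that $\omega$-regular prophecies always repair this failure. Their algorithm for safety matrices is doubly exponential in the system, and they ask for complete methods that scale.

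\subsection{Few Witnesses}

In both introductory examples of \cite{BF}, the witness depends on the future but is \emph{unique}. It is natural to ask how much of the cost of alternation remains when there are few witnesses.

On finite words, the answer is classical. Inclusion in an automaton with boundedly many accepting runs per word is decidable in polynomial time, by counting runs \cite{SH}. On infinite words, the question has been open even for one accepting run per word, that is, for unambiguous B\"uchi automata \cite{BKKMW,LP,BKS}. The published bounds leave the whole range from $\mathsf{NL}$ to $\PSPACE$.

\subsection{The Exact Complexity}

We close this gap. Informally, our main result is the following.

\begin{center}
\parbox{0.9\columnwidth}{\emph{Inclusion in a B\"uchi automaton with boundedly many accepting runs per word is complete for nondeterministic space $\log^2 n$. Hardness holds already for universality of unambiguous automata.}}
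\end{center}

\noindent
The problem is therefore, unconditionally, neither in $\mathsf{NL}$ nor $\PSPACE$-hard under logspace reductions. It is in $\mathsf{P}$ if and only if $\NLL\subseteq\mathsf{P}$.

Because the upper bound is on space, it carries over to automata that are too large to write down. We obtain that $\forall^*\exists^*$ model checking with few witnesses is $\PSPACE$-complete, even if the formula is part of the input and the system is given by circuits.

\subsection{The Limits of Counting}

On finite words, counting needs no bound on the ambiguity. One can decide in polynomial time whether two arbitrary automata have the same number of accepting runs on every word \cite{Sch,Tzeng}. We show that this problem is $\PSPACE$-hard on infinite words, even when the numbers are at most exponential in the size of the automata.

\subsection{Structure}

Section~\ref{sec:overview} sketches the ideas, Section~\ref{sec:related} covers earlier work, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:main} states the main theorems and applies them to HyperLTL. We prove the upper bounds in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}. Section~\ref{sec:count} treats counting, and Section~\ref{sec:discussion} returns to prophecies.

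\section{Overview}\label{sec:overview}

\subsection{Unambiguity in the Limit}

Take the alphabet $\{0,1,2,3\}$. Let $\D_0$ accept if each of $1,2,3$ occurs infinitely often. For $i\in\{1,2,3\}$, let $\D_i$ accept if $i$ occurs infinitely often and its cyclic successor in $\{1,2,3\}$ does not. These four languages partition the words with infinitely many nonzero letters.

No single automaton has to look for all nonzero letters at once. Each $\D_i$ follows two of them, and $\D_0$ waits for them in turn. This option of checking recurring events one after another has no analogue on finite words.

\subsection{Why $\log^2 n$ Bits Suffice}

Suppose an unambiguous automaton with $n$ states rejects $ue^\omega$. If we modify the period $e$, runs that used to wait in a loop may become accepting. Of two such runs, at most one can become accepting while the other keeps waiting. Otherwise, we could interleave the two modifications and obtain two accepting runs.

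The waiting runs thus form a tournament, and a tournament has a dominating set of logarithmic size. By forcing $O(\log n)$ runs to wait, we disable all of them. This takes $O(\log^2 n)$ bits. We then show that the remaining work is linear algebra in \emph{polynomial} dimension, which fits into the same space.

\subsection{Why $\log^2 n$ Bits Are Needed}

We build an unambiguous automaton with $2^{O(k)}$ states that detects infinitely many mismatches between vectors of $k^2$ bits. The vectors are cut into $k$ blocks. A monitor follows one block exactly and, on average, a constant number of hash bits of each other block. If two blocks keep producing mismatches, one of their monitors notices the other block. This is enough to elect a unique monitor that accepts.

\section{Related Work}\label{sec:related}

\subsubsection{Hyperproperty Verification}
The standard algorithm eliminates quantifiers by complementation \cite{FRS}, and the last complementation can be replaced by an inclusion check \cite{AutoHyper}. Game-based verification is due to Coenen et al.~\cite{Coenen}. Its completeness with prophecies was proved in \cite{BF} and extended to all quantifier prefixes by Winter and Zimmermann \cite{WZ}. Finkbeiner et al.~\cite{FHT} verify specifications that bound the number of related traces. For us, such a bound is a parameter of the instance.

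\subsubsection{Unambiguous Automata}
Polynomial-time inclusion tests are known for strongly unambiguous B\"uchi automata \cite{BL} and some further subclasses \cite{IL}. Baier et al.~\cite{BKKMW} decide in $\mathsf{NC}$ whether an unambiguous automaton accepts \emph{almost} all words. The general problem is still listed as open in \cite{BKS}. Our spectral analysis of components follows \cite{BKKMW} and Kiefer and Mascle \cite{KM}. Our final linear test adapts the counting methods for finite words \cite{Sch,SH}.

\subsubsection{Combinatorial Tools}
The halving argument for tournaments is classical (see \cite{MV}), and a relative of it underlies Yannakakis's protocol for unambiguous communication \cite{Yan}. For $d>1$, we use sampling in the style of Clarkson \cite{Clarkson}. Our hash family is a form of digital net \cite{Nied}, obtained with the powering construction of Alon et al.~\cite{AGHP}. The automata in Section~\ref{sec:count} move to next and last occurrences of events, like the turtle programs of \cite{STV}.

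\section{Preliminaries}\label{sec:prelim}

\subsubsection{B\"uchi Automata}
A B\"uchi automaton $\B$ has a finite set $Q$ of states, initial states $Q_0$, accepting states $F$, and transitions labeled by letters. A run is accepting if it visits $F$ infinitely often. The automaton is \emph{$d$-ambiguous} if every infinite word has at most $d$ accepting runs from $Q_0$, and \emph{unambiguous} if $d=1$. For fixed $d$, this can be checked in $\mathsf{NL}$ by searching for $d+1$ runs. The automaton is \emph{trim} if every state lies on an accepting run from $Q_0$.

A \emph{$y$-path} is a path labeled by the finite word $y$, and a \emph{$y$-loop} is a closed $y$-path. A path is \emph{marked} if some state after its first is in $F$. We write $\delta(P,y)$ for the set of endpoints of $y$-paths from $P\subseteq Q$.

Let $M(y)_{p,q}$ be the number of $y$-paths from $p$ to $q$, so $M(yz)=M(y)M(z)$. Let $\alpha$ be the characteristic row vector of $Q_0$. If $\B$ is trim and $d$-ambiguous, all entries of all $M(y)$ are at most $d$. For a matrix $P$, we write $P_{C,D}$ for a submatrix and $P_C$ for $P_{C,C}$.

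\subsubsection{HyperLTL}
A transition system $\TS$ is a finite graph on a set $S$ of states, with initial states and a labeling by sets of atomic propositions. Every state has a successor. A path of $\TS$ is infinite and starts in an initial state. A $\forall^*\exists^*$ formula has the form
\[
\varphi=\forall\pi_1\ldots\pi_\ell.\exists\pi'_1\ldots\pi'_{\ell'}.\ \psi,
\]
where $\psi$ is an LTL formula whose propositions are indexed by the variables. A \emph{witness} for an $\ell$-tuple of paths is an $\ell'$-tuple of paths such that their labels together satisfy $\psi$. We have $\TS\models\varphi$ if every $\ell$-tuple has a witness.

\subsubsection{Space Complexity}
Logarithms are binary, and completeness refers to logspace reductions. We use two standard facts.

First, nondeterministic space $s(n)\ge\log n$ is closed under complement \cite{Imm,Sze}. A nondeterministic machine can therefore call subroutines of the same space bound, by guessing and verifying their answers.

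Second, ranks and iterated products of integer matrices are computable in $\mathsf{NC}^2$ \cite{IMR,Cook}, and hence in deterministic space $O(\log^2 n)$ \cite{Bor}. As usual, intermediate results are recomputed bit by bit and never stored.

The exponential time hypothesis (ETH) \cite{IP} states that, for some $c>0$, 3-SAT with $N$ variables has no algorithm running in time $O(2^{cN})$.

\section{Verification with Few Witnesses}\label{sec:main}

The following is our main result.

\begin{theorem}\label{thm:main}
For every fixed $d\ge1$, universality, equivalence, and inclusion of $d$-ambiguous B\"uchi automata are $\NLL$-complete. Hardness holds for unambiguous automata over two letters.
\end{theorem}

Our proof also determines how time and counterexample length depend on $d$. The automaton on the left of an inclusion may be arbitrary.

\begin{theorem}\label{thm:d}
Let $\A$ be a B\"uchi automaton with $m$ states, let $\B$ be $d$-ambiguous with at most $n$ states, where $n\ge2$, and let $N$ be their total size.
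\begin{enumerate}
\item Given $d$, the inclusion $\Lang(\A)\subseteq\Lang(\B)$ is decidable in nondeterministic space $O(d^2\log^2N)$, and in deterministic time $N^{O(1)}n^{O(d\log n)}$. If it fails, it has a counterexample $uv^\omega$ with $|uv|\le m\,n^{O(d\log n)}$.
\item For all $k\ge1$ and $d\le2^k$, some non-universal $d$-ambiguous automaton with $2^{O(k)}$ states accepts every $uv^\omega$ with $|v|<2^{dk^2}$.
\item Under ETH, there is an $\varepsilon>0$ such that for no $d$ is universality of $d$-ambiguous automata over two letters decidable in time $O(n^{\varepsilon d\log n})$.
\end{enumerate}
\end{theorem}

Before proving these theorems, we apply them to HyperLTL.

\begin{definition}
An instance $(\TS,\varphi)$ has \emph{witness bound $d$} if every tuple of universal paths has at most $d$ witnesses.
\end{definition}

\begin{corollary}\label{cor:hyper}
Consider $\forall^*\exists^*$ model checking on instances with witness bound $d$.
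\begin{enumerate}
\item For fixed $d$ and $\varphi$, the problem is in $\NLL$. It is $\NLL$-hard for $d=1$ and one fixed $\forall\exists$ formula.
\item If $\varphi$ and $d$ (in unary) are part of the input, the problem is $\PSPACE$-complete, whether $\TS$ is given explicitly or by Boolean circuits.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\A$, over the alphabet $S^\ell$, accept the $\ell$-tuples of paths. Let $\B$ check that its input is such a tuple, guess $\ell'$ further paths, and run the tableau automaton of $\psi$ \cite{VW}. The tableau has $2^{O(|\psi|)}$ states and is unambiguous, since its accepting run records the true subformulas. Accepting runs of $\B$ thus correspond to witnesses. So $\B$ is $d$-ambiguous, and $\TS\models\varphi$ iff $\Lang(\A)\subseteq\Lang(\B)$.

In case 1, both automata are computable in logarithmic space. In case 2, they have exponential size and their bits are computable in polynomial space. Theorem~\ref{thm:d} and Savitch's theorem give the upper bounds. Case 2 contains LTL model checking ($\ell'=0$), which is $\PSPACE$-hard \cite{SC}.

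For hardness in case 1, take an unambiguous $\B$ over $\{0,1\}$, completed by a rejecting sink. The system has two disjoint parts. The first is a complete graph, with self-loops, on two initial states labeled $\{g\}$ and $\{g,a\}$. The states of the second are the transitions of $\B$, with edges between consecutive transitions. A transition is initial if it leaves $Q_0$, carries $a$ if it reads $1$, and carries $f$ if it enters $F$. Take
\begin{align*}
\forall\pi.\exists\pi'.\ &\big(g_\pi\land\neg g_{\pi'}\land\Box(a_\pi\leftrightarrow a_{\pi'})\land\Box\Diamond f_{\pi'}\big)\\
{}\lor{}&\big(\neg g_\pi\land\Box(g_{\pi'}\land\neg a_{\pi'})\big).
\end{align*}
A path in the second part has exactly one witness. A path in the first part spells a word, and its witnesses are the accepting runs on that word. So the witness bound is $1$, and the formula holds iff $\B$ is universal.
\end{proof}

\section{The Upper Bound}\label{sec:upper}

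We prove part 1 of Theorem~\ref{thm:d}, which implies the upper bounds in Theorem~\ref{thm:main}. Useless states can be recognized in $\mathsf{NL}$, so we assume that $\B$ is trim. For a state $a$ of $\A$, let $U_a$ be the set of words that lead from an initial state of $\A$ to $a$.

\subsection{Pinning Runs}

\begin{definition}
A \emph{pin} is a pair $(p,s)\in Q^2$. A word $y$ \emph{respects} it if $p$ has an unmarked $y$-loop and $s$ has a $y$-loop. For a set $K$ of pins, $T(a,K)$ is the set of words that label a marked loop at $a$ in $\A$ and respect every pin in $K$.

The pin $(p,s)$ is \emph{active under $K$} (with respect to $a$) if there are $y,z\in T(a,K)$ with a $y$-path from $p$ to $s$ and a marked $z$-loop at $s$.
\end{definition}

The set $T(a,K)$ consists of nonempty words and is closed under concatenation. Enlarging $K$ can only deactivate pins.

Suppose for this subsection that $\Lang(\A)\not\subseteq\Lang(\B)$. The difference is $\omega$-regular, so it contains a word $ue^\omega$. By unrolling the period, we may assume that $u\in U_a$ and that $e$ labels a marked loop at $a$, for some $a$. Replace $e$ by a power such that $e$ and $ee$ connect the same pairs of states of $\B$. Then replace $u$ by $ue$. Define
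\[
I=\delta(Q_0,u),\qquad \Fix=\{q\mid q\text{ has an $e$-loop}\}.
\]
We record three facts.
\begin{itemize}
\item We have $\delta(I,e)=I$.
\item Every $e^n$-path is in $\Fix$ after some prefix $e^i$, because two of these $n+1$ states coincide.
\item The word $e$ respects all pins in $\Pi=(I\cap\Fix)\times\Fix$. Indeed, a marked $e$-loop at a state of $I$ would give an accepting run on $ue^\omega$.
\end{itemize}

\begin{lemma}\label{lem:tournament}
For all $\kappa_0,\dots,\kappa_d\in\Pi$, not necessarily distinct, some $\kappa_i$ is inactive under $\{\kappa_j\mid j\ne i\}$.
\end{lemma}

\begin{proof}
Suppose that each $\kappa_i=(p_i,s_i)$ is active, as shown by words $y_i,z_i$. For each $i$, we define an accepting run $\rho_i$ on
\[
u\,y_0\cdots y_d\,(z_0\cdots z_d)^\omega .
\]
It reaches $p_i$ on $u$, loops at $p_i$ on each $y_j$ with $j<i$, and moves to $s_i$ on $y_i$. On every later factor it loops at $s_i$. The loops exist because $y_j$ and $z_j$ respect $\kappa_i$ for $j\ne i$. On $z_i$ we choose a marked loop. If $s_i=p_i$, we choose unmarked loops on all $z_j$ with $j\ne i$.

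Since $\B$ is $d$-ambiguous, $\rho_i=\rho_j$ for some $i<j$. Comparing the states after $y_i$ gives $s_i=p_j$, and comparing them after $y_j$ gives $s_i=s_j$. Hence $s_j=p_j$, so $\rho_j$ is unmarked on $z_i$. But $\rho_i$ is marked there, a contradiction.
\end{proof}

Set $b=(2d-1)(\lfloor2\log n\rfloor+1)$.

\begin{lemma}\label{lem:pins}
There is a set $K\subseteq\Pi$ with $|K|\le b$ under which no pin of $\Pi$ is active.
\end{lemma}

\begin{proof}
Start with $K=\emptyset$. Let $X\subseteq\Pi$ be the set of pins active under $K$, and suppose $X\neq\emptyset$. Draw $2d$ pins from $X$ independently and uniformly. By Lemma~\ref{lem:tournament} and monotonicity, at most $d$ of the draws are active under the other $2d-1$ draws. By symmetry, the last draw is active under the others with probability at most $1/2$.

So some $2d-1$ pins leave at most half of $X$ active. Add them to $K$ and repeat. As $|\Pi|\le n^2$, at most $\lfloor2\log n\rfloor+1$ repetitions are needed.
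\end{proof}

\subsection{Components and Samples}

Lemma~\ref{lem:pins} concerns only states in $\Fix$. It says nothing about accepting loops at other states, and an algorithm knows neither $e$ nor $\Fix$. We now show that polynomially many words, chosen without this knowledge, are enough to handle those loops.

Fix any $a$ and $K$ such that $T=T(a,K)$ is nonempty. Let $G$ be the graph on $Q$ with an edge $(p,q)$ whenever some word in $T$ labels a path from $p$ to $q$. This graph is transitive. A \emph{component} is a strongly connected component of $G$, possibly a single state without an edge. For every component $C$, we have
\begin{equation}\label{eq:mult}
M(yz)_C=M(y)_C\,M(z)_C\qquad(y,z\in T).
\end{equation}

A state is \emph{winning} if it has a marked $y$-loop for some $y\in T$. If one state of a component is winning, all are, and we call the component winning. For $Y\subseteq T$, a component $C$ is \emph{$Y$-mortal} if $M(y)_C=0$ for some $y\in Y^+$. Otherwise it is \emph{$Y$-immortal}.

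\begin{definition}
A \emph{sample} is a nonempty finite list $Y$ of words from $T$ such that each edge of $G$ is realized by a word in $Y$. The set $\Pos(Y)$ consists of the states that lie in, or have an edge to, a winning $Y$-immortal component.
\end{definition}

The first part of the next lemma is the mortality criterion of \cite{KM}.

\begin{lemma}\label{lem:spectral}
Let $Y$ be a sample and $P=\frac1{|Y|}\sum_{y\in Y}M(y)$.
\begin{enumerate}
\item A component $C$ is $Y$-immortal iff $1$ is an eigenvalue of $P_C$.
\item No edge of $G$ joins two distinct $Y$-immortal components.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $P^t$ is the average of $M(y)$ over all products $y$ of $t$ words from $Y$. Its entries are therefore at most $d$. By (\ref{eq:mult}), $(P^t)_C=(P_C)^t$.

If $C$ is immortal, the entries of $(P_C)^t$ sum to at least $1$ for all $t$. So $P_C$ has spectral radius $1$, which is an eigenvalue by the Perron--Frobenius theorem. If $M(x)_C=0$ for some $x\in Y^+$, the fraction of products that avoid $x$ tends to $0$. Then $(P_C)^t\to0$, and $1$ is not an eigenvalue.

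Now suppose an edge leads from $D$ to $C\ne D$, where both are immortal. Since $Y$ is a sample, $P_D$ and $P_C$ are irreducible and $P_{D,C}\ne0$. Take strictly positive vectors with $\mu P_D=\mu$ and $P_C\nu=\nu$. Then
\begin{align*}
\mu\,(P^{t+1})_{D,C}\,\nu&\ \ge\ \sum_{i=0}^t\mu\,(P_D)^iP_{D,C}(P_C)^{t-i}\nu\\
&\ =\ (t+1)\,\mu P_{D,C}\,\nu .
\end{align*}
The right-hand side is unbounded in $t$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sound}
For every sample $Y$, there is an $x\in Y^+$ such that every state from which $\B$ accepts $x^\omega$ lies in $\Pos(Y)$.
\end{lemma}

\begin{proof}
Concatenate one word of $Y$ with, for each $Y$-mortal component $C$, a word that makes its matrix zero. By (\ref{eq:mult}), the result $x$ satisfies $M(x)_C=0$ for all $Y$-mortal $C$.

In an accepting run on $x^\omega$, the states after the prefixes $x^i$ form a path in $G$. They eventually stay in one component $C$. As $M(x)_C\ne0$, this component is $Y$-immortal. Some state of $C$ recurs with a visit to $F$ in between, so $C$ is winning.
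\end{proof}

The following lemma is the key to the space bound. It holds for \emph{every} sample, although a sample may fail to reveal that a component is $T$-mortal.

\begin{lemma}\label{lem:complete}
If $\Lang(\A)\not\subseteq\Lang(\B)$, there are $a$, $K$ with $|K|\le b$ and $T(a,K)\ne\emptyset$, and $u'\in U_a$ such that
\[
\delta(Q_0,u')\cap\Pos(Y)=\emptyset\quad\text{for every sample }Y.
\]
\end{lemma}

\begin{proof}
Take $a,u,e$ as above and $K$ from Lemma~\ref{lem:pins}. Then $e\in T$. As in the previous proof, choose $x\in T$ with $M(x)_C=0$ for all $T$-mortal components $C$. Put
\[
u'=u\,e^n\,(x\,e^n)^n .
\]
Since all words of $T$ loop at $a$, we have $u'\in U_a$.

Consider a $u'$-path from $Q_0$ to a state $q$. After some prefix $ue^i$ with $i\le n$, it is in a state $p\in I\cap\Fix$. Two of the $n+1$ states that delimit the factors $xe^n$ coincide. So one such factor starts and ends in the same component $D$. Within that factor, the states after $x,xe,\dots,xe^n$ also lie in $D$, and one of them is a state $s\in\Fix$.

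We draw two conclusions. First, $M(x)_D\ne0$, so $D$ is $T$-immortal and hence $Y$-immortal. Second, a word of $T$ leads from $p$ to $s$, and $(p,s)\in\Pi$ is inactive under $K$. So $D$ is not winning.

The state $q$ is reachable from $D$ in $G$. If $q\in\Pos(Y)$, transitivity gives an edge from $D$ to a winning $Y$-immortal component. That component differs from $D$, contradicting Lemma~\ref{lem:spectral}.
\end{proof}

\subsection{The Linear Test}

Searching directly for a word that avoids $\Pos(Y)$ would be a general non-universality problem. We use a linear relaxation.

Add to $Q$ an isolated initial state $*$ with a self-loop on every letter, and extend $\alpha$ and $M$ accordingly. Let
\[
r(u)=(\alpha M(u))^{\otimes d}.
\]
Its coordinates are indexed by $(Q\cup\{*\})^d$. They are the monomials of degree at most $d$ in the path counts $(\alpha M(u))_q$ for $q\in Q$. The coordinate $\mathbf{o}=(*,\dots,*)$ is always $1$. Let $J=(\Pos(Y)\cup\{*\})^d\setminus\{\mathbf{o}\}$. We say that $(a,K,Y)$ \emph{passes} if there is a vector $c\in\mathbb{Q}^J$ with
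\begin{equation}\label{eq:test}
\sum_{j\in J}c_j\,r(u)_j=1\qquad\text{for all }u\in U_a .
\end{equation}

\begin{proposition}\label{prop:test}
For each $(a,K)$ with $|K|\le b$ and $T(a,K)\ne\emptyset$, choose any sample $Y$. Then $\Lang(\A)\subseteq\Lang(\B)$ iff all these triples pass.
\end{proposition}

\begin{proof}
If the inclusion fails, the word $u'$ from Lemma~\ref{lem:complete} has $r(u')_j=0$ for all $j\in J$. The corresponding triple does not pass.

Suppose the inclusion holds. Fix a triple, take $x$ from Lemma~\ref{lem:sound}, and let $\beta_q$ be the number of accepting runs from $q$ on $x^\omega$. The number of accepting runs on $ux^\omega$ is
\[
X(u)=\sum_{q\in\Pos(Y)}(\alpha M(u))_q\,\beta_q .
\]
For $u\in U_a$, the word $ux^\omega$ is in $\Lang(\A)$, so $X(u)\in\{1,\dots,d\}$. Hence
\begin{equation}\label{eq:poly}
1-\prod_{i=1}^d\Big(1-\frac{X(u)}{i}\Big)=1 .
\end{equation}
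The left-hand side is a polynomial of degree at most $d$, without constant term, in the path counts of the states in $\Pos(Y)$. Its coefficients solve (\ref{eq:test}).
\end{proof}

\subsection{Space, Time, and Counterexamples}

The algorithm enumerates all pairs $(a,K)$ with $|K|\le b$ and applies Proposition~\ref{prop:test}. One pair takes $O(\log m+d\log^2n)$ bits.

\subsubsection{Computing a Sample}
Form the product of $\A$ with two copies of $\B$ per pin and one further copy of $\B$. The first copy of each pin may not enter $F$. Two flags record whether $\A$ and the further copy have entered an accepting state. This graph has $m\,n^{O(d\log n)}$ vertices. Nonemptiness of $T$, the edges of $G$, and the winning states are all reachability questions in it.

For each edge of $G$, take the label of the lexicographically least shortest product path that realizes it. Add one word of $T$ chosen in the same way. This gives a sample $Y$ with at most $n^2+1$ words.

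These words are too long to store. However, distances in the product are computable in nondeterministic space $O(\log N+d\log^2n)$, so each word $y$ can be generated letter by letter in that space. For $i\le d$, we decide $M(y)_{p,q}\ge i$ by guessing $i$ distinct paths alongside. Thus the entries of $P$ are available within the claimed space. Lemma~\ref{lem:spectral} then yields $\Pos(Y)$ by rank computations in dimension at most $n$.

\subsubsection{Evaluating the Test}
Put $t_0=m(n+1)^d$. To a $u$-path of $\A$ from an initial state to $a'$, assign the vector $\mathbf{1}_{a'}\otimes r(u)$, which has dimension at most $t_0$. Extending a path by a transition acts linearly on these vectors. So the spans of the vectors of paths of length at most $t$ grow strictly with $t$ until they stabilize. It follows that (\ref{eq:test}) holds for all $u\in U_a$ if it holds for those with $|u|<t_0$.

Sum over all paths of $\A$ of length below $t_0$ from an initial state to $a$, with label $u$, to obtain the Gram matrix
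\[
\Gamma=\sum r(u)^{\top}r(u).
\]
The rank of a principal submatrix of $\Gamma$ is the rank of the corresponding columns of the matrix with rows $r(u)$. Hence the triple passes iff
\[
\operatorname{rank}\Gamma_J=\operatorname{rank}\Gamma_{J\cup\{\mathbf{o}\}} .
\]
Each entry of $\Gamma$ is a sum of entries of $\sum_{t<t_0}H^t$, where
\[
H=\sum_{\sigma}M_{\A}(\sigma)\otimes M(\sigma)^{\otimes2d}
\]
and $M_\A(\sigma)$ is the transition matrix of $\A$ for the letter $\sigma$. All dimensions and bit lengths are $N^{O(1)}n^{O(d)}$. The test therefore runs in deterministic space $O(d^2\log^2N)$, given the subroutines above. This proves the space bound.

With breadth-first search and Gaussian elimination, the same algorithm takes time $N^{O(1)}n^{O(d\log n)}$.

\subsubsection{Counterexamples}
Kiefer and Mascle \cite{KM} prove the following. If a finite set of nonnegative integer $n\times n$ matrices has joint spectral radius at most $1$ and some product is zero, then some product of at most $n^5$ factors is zero. Our matrices have bounded products, so the word $x$ in Lemma~\ref{lem:sound} can be built from at most $n^5+1$ words of $Y$.

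Suppose a triple does not pass. Then (\ref{eq:poly}) fails for some $u\in U_a$ with $|u|<t_0$. Since $X(u)\le d$, we get $X(u)=0$. So $ux^\omega$ is a counterexample of the claimed length. This completes part 1 of Theorem~\ref{thm:d}.

\section{The Lower Bound}\label{sec:lower}

Fix $L\ge1$. A \emph{round} is a binary word of length $2L$ that interleaves the bits of two vectors $c,c'\in\FF_2^L$. Every infinite binary word is a sequence of rounds $(c_0,c'_0)(c_1,c'_1)\cdots$. Put
\[
z_t=c'_t+c_{t+1}.
\]
We say there is a \emph{mismatch} at time $t$ if $z_t\ne0$. The core of the lower bound is the following construction.

\begin{proposition}\label{prop:mismatch}
For $L=k^2$, the words with infinitely many mismatches are accepted by an unambiguous B\"uchi automaton with $2^{O(k)}$ states. It can be constructed in space $O(k)$.
\end{proposition}

\subsection{Hash Functions}

\begin{lemma}\label{lem:hash}
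There are linear forms $h_{j,r}\colon\FF_2^k\to\FF_2$, for $1\le j\le k$ and $1\le r\le7k$, with the following property. For every $v\ne0$, all the \emph{levels}
\[
\lambda_j(v)=\min\{r\mid h_{j,r}(v)=1\}
\]
exist, and $\sum_j\lambda_j(v)<8k$. The forms can be found and evaluated in space $O(k)$.
\end{lemma}

\begin{proof}
Embed $\FF_2^k$ linearly into the field $\mathbb{K}$ with $2^{17k}$ elements, and fix a nonzero linear form $\tau\colon\mathbb{K}\to\FF_2$. For independent uniform $\xi,\eta\in\mathbb{K}$, let
\[
h_{j,r}(v)=\tau\big(v\,\eta\,\xi^{7k(j-1)+r-1}\big).
\]

Fix $v\ne0$ and $7k$ distinct index pairs. The corresponding powers of $\xi$ are linearly dependent over $\FF_2$ only if $\xi$ is a root of one of fewer than $2^{7k}$ nonzero polynomials of degree below $7k^2$. As $7k^2\le2^{3k}$, this has probability at most $2^{-7k}$. If the powers are independent, so are the $7k$ resulting linear forms in $\eta$. Altogether, the $7k$ values $h_{j,r}(v)$ all vanish with probability at most $2^{1-7k}$.

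Call $(\xi,\eta)$ \emph{bad} if there are $v\ne0$ and $g_1,\dots,g_k\ge0$ with sum $7k$ such that $h_{j,r}(v)=0$ whenever $r\le g_j$. There are at most $\binom{8k}{k}<2^{5k}$ choices of the $g_j$. So a pair is bad with probability below $2^k2^{5k}2^{1-7k}\le1$. For any other pair, all levels exist and $\sum_j(\lambda_j(v)-1)<7k$.

An irreducible polynomial defining $\mathbb{K}$, the pair $(\xi,\eta)$, the vector $v$, and the sequence $(g_j)$ in unary each take $O(k)$ bits. Exhaustive search thus finds a suitable pair in space $O(k)$.
\end{proof}

\subsection{Electing a Block}

Split $z_t$ into blocks $z_t^1,\dots,z_t^k\in\FF_2^k$. Block $i$ is \emph{live} if $z_t^i\ne0$ for infinitely many $t$. Its \emph{memory} $v_t^i$ is the last nonzero vector among $z_0^i,\dots,z_{t-2}^i$, and is undefined if there is none. The delay ensures that $v_t^i$ is known when round $t$ begins.

Block $i$ \emph{sees} block $j\ne i$ at time $t$ if $v_t^i$ is defined and
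\[
h_{i,r}(z_t^j)=1\quad\text{for some }r\le\lambda_j(v_t^i).
\]
We write $i\rhd j$ if this happens infinitely often. In that case $j$ is live.

\begin{lemma}\label{lem:see}
If $i\ne j$ are live, then $i\rhd j$ or $j\rhd i$.
\end{lemma}

\begin{proof}
Let $p=\liminf\lambda_j(z_t^i)$ and $q=\liminf\lambda_i(z_t^j)$, each taken over the times at which the argument is nonzero. By symmetry, assume $q\le p$. Since $i$ is live, $\lambda_j(v_t^i)\ge p$ for all large $t$. Moreover, $h_{i,q}(z_t^j)=1$ for infinitely many $t$. Hence $i\rhd j$.
\end{proof}

A \emph{candidate} is a live block $i$ such that $i\rhd j$ holds for no $j<i$. A \emph{leader} is a candidate $i$ such that $i\rhd j$ holds for no candidate $j$.

\begin{lemma}\label{lem:leader}
If some block is live, there is exactly one leader.
\end{lemma}

\begin{proof}
The least live block is a candidate. Let $i^*$ be the greatest candidate. Since $i^*\rhd j$ implies $j>i^*$, it is a leader. For any other candidate $i$, we have $i<i^*$, so $i^*\rhd i$ fails. Lemma~\ref{lem:see} gives $i\rhd i^*$, so $i$ is not a leader.
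\end{proof}

The point of this rule is that a live block fails to be a candidate because of a \emph{recurring} event. A leader can therefore check its rivals one at a time.

\subsection{Automaton Construction}

\begin{proof}[Proof of Proposition~\ref{prop:mismatch}]
The \emph{monitor} for $i$ is a deterministic automaton that reports, at the end of round $t+1$, whether $z_t^i\ne0$ and which blocks $i$ sees at time $t$. During rounds $t$ and $t+1$, it keeps $v_t^i$ and accumulates $z_t^i$ and the bits
\[
h_{i,r}(z_t^j)\qquad(j\ne i,\ r\le\lambda_j(v_t^i)).
\]
All of these are linear in the input. By Lemma~\ref{lem:hash}, there are fewer than $8k$ hash bits. Only two values of $t$ are pending at once, so the monitor has $2^{O(k)}$ states.

A \emph{fresh} monitor can be started at the beginning of any round, treating the remaining suffix as its input. Its memory is at all times either undefined or equal to the true memory. So it reports only true sightings. If its block is live, it eventually reports all of them.

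For each $i$ and each $J\subseteq\{i+1,\dots,k\}$, we define a deterministic automaton $\D_{i,J}$. It runs the monitor for $i$ forever. A step is \emph{red} if this monitor reports a block outside $J$. In parallel, $\D_{i,J}$ repeats the following tasks.
\begin{enumerate}
\item Wait for a report that $z_t^i\ne0$.
\item For each $j\in J$ in turn, wait until $i$ sees $j$. Then start a fresh monitor for $j$ and wait until it sees a block below $j$.
\end{enumerate}
Each completion of the list leads through a \emph{green} state. At most two monitors run at once, so $\D_{i,J}$ has $2^{O(k)}$ states. It accepts if red occurs finitely often and green infinitely often.

Green occurs infinitely often iff $i$ is live and every $j\in J$ satisfies $i\rhd j$ and is not a candidate. Here we use that $i\rhd j$ makes $j$ live, so that a fresh monitor for $j$ eventually reports all sightings. Red occurs finitely often iff $i\rhd j$ implies $j\in J$. Thus $\D_{i,J}$ accepts iff $i$ is a leader and $J=\{j\mid i\rhd j\}$. By Lemma~\ref{lem:leader}, these languages partition the words with infinitely many mismatches.

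Finally, take two copies of $\D_{i,J}$, both with an initial state. The first has no accepting states. The second has no red steps, and its green states are accepting. A run may pass from the first copy to the second only on a red step. An accepting run must switch at the last red step, or start in the second copy if there is none. So this B\"uchi automaton is unambiguous. The disjoint union over the at most $k2^k$ pairs $(i,J)$ is as required, and its transitions are computable in space $O(k)$.
\end{proof}

\subsection{The Reduction}

Let $\R$ be a deterministic finite automaton that accepts a set of rounds. We view these rounds as the edges of a graph on $\FF_2^L$. Call an infinite word a \emph{computation} if $\R$ accepts all its rounds and it has finitely many mismatches. A computation exists iff the graph has a cycle.

\begin{lemma}\label{lem:reduction}
Let $L=dk^2$. In space $O(k+\log d+\log|\R|)$, one can construct a $d$-ambiguous automaton with $|\R|\,d^{O(1)}2^{O(k)}$ states that rejects exactly the computations.
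\end{lemma}

\begin{proof}
Split the coordinates into $d$ groups of size $k^2$. Take the disjoint union of $d$ copies of the automaton from Proposition~\ref{prop:mismatch}, each of which skips the bits outside its group. Intersect it with the deterministic safety automaton that checks all rounds with $\R$. Then add a deterministic automaton for the words with a round that $\R$ rejects. The two parts accept disjoint languages.
\end{proof}

\subsubsection{Encoding a Machine}
Consider a nondeterministic Turing machine with a read-only input of length $N$ and a binary work tape of length $s$, where $\log N\le s\le N^{O(1)}$. Encode a configuration by three fields:
\begin{itemize}
\item a header of $O(\log N)$ bits, holding the control state and the head positions;
\item the work tape;
\item a clock, least significant bit first, long enough to count all configurations.
\end{itemize}
This takes $O(s)$ bits, and we can reach any larger length by extending the clock.

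The graph has two kinds of edges. The first performs a machine step and increments the clock without overflow. The second leads from any accepting configuration to the initial one with clock $0$. Every cycle uses an edge of the second kind, so a cycle exists iff the machine accepts.

To recognize the edges, $\R$ stores the two headers and then checks the interleaved tapes and clocks position by position. It has $N^{O(1)}$ states and is constructible in logarithmic space.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds were shown in Section~\ref{sec:upper}. For a machine with $s=O(\log^2N)$, apply Lemma~\ref{lem:reduction} with $d=1$ and $k=O(\log N)$. This produces, in logarithmic space, an unambiguous automaton that is universal iff the machine rejects. Since $\NLL$ is closed under complement, universality is hard for it. Universality is a special case of both inclusion and equivalence.
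\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:d}, parts 2 and 3]
For part 2, let $L=dk^2$ and let $\R$ check that $c'=c+1$ modulo $2^L$. Lemma~\ref{lem:reduction} gives a non-universal automaton with $2^{O(k)}$ states. If it rejects $uv^\omega$, then $c_t$ eventually counts modulo $2^L$. The sequence of rounds also eventually has period $|v|$. So $2^L$ divides $|v|$.

For part 3, note that 3-SAT with $N$ variables and no repeated clauses has inputs of polynomial length and is decidable in space $O(N)$. Fix $d$ and take $k=O(\sqrt{N/d})$. For large $N$, Lemma~\ref{lem:reduction} produces an automaton with $n\le2^{\gamma k}$ states in time $2^{O(k)}$, where $\gamma$ does not depend on $d$. Now $n^{\varepsilon d\log n}\le2^{\varepsilon\gamma^2dk^2}=2^{O(\varepsilon N)}$, again with a constant independent of $d$. For small enough $\varepsilon$, such an algorithm contradicts ETH.
\end{proof}

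\section{Counting Beyond Few Witnesses}\label{sec:count}

Our upper bound uses the bound on the ambiguity to select pins. This bound cannot simply be dropped, even for the counting problem that linear algebra solves on finite words.

\begin{theorem}\label{thm:count}
It is $\PSPACE$-hard to decide whether two B\"uchi automata have the same number of accepting runs on every word. This holds even if their ambiguity is at most exponential in their size.
\end{theorem}

\begin{proof}
Encode a polynomial-space machine by $\R$ as above, with $L$ polynomial. We construct two automata whose numbers of accepting runs differ by $1$ on computations and agree on all other words.

Say that coordinate $s$ \emph{fires} at time $t$ if bit $s$ of $z_t$ is $1$. Add a coordinate $0$ that never fires. Consider the following nondeterministic program, which reads $z_0z_1\cdots$. It always \emph{watches} one coordinate, initially $0$, and aborts if it reads a letter at which that coordinate fires. In stage $s=1,\dots,L$, it chooses one of four options, each with a sign.
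\begin{enumerate}
\item[(a)] Do nothing. The sign is $+$.
\item[(b)] Read through the next firing of $s$. The sign is $-$.
\item[(c)] Read through some firing of $s$, then switch to watching $s$. The sign is $+$.
\item[(d)] Do (c), then read through the next firing of the previously watched coordinate. The sign is $-$.
\end{enumerate}
After stage $L$, it reads forever in an accepting state. The sign of a run is the product of the chosen signs.

Each sequence of options admits at most one accepting run, from any starting point. Indeed, the last switch must occur at the last firing of its coordinate. Each earlier switch must occur at the last firing of its coordinate before the next switch. All other moves are deterministic. So there are at most $4^L$ accepting runs.

We write $[\cdot]$ for the truth value of a condition. Suppose stage $s$ starts at time $t$ while $w$ is watched, and let $W=[w\text{ never fires from $t$ on}]$. We claim that the signed number of accepting continuations is
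\[
W\cdot\prod_{s'\ge s}[s'\text{ fires finitely often}].
\]
This is clear for $s=L+1$. Assume it for $s+1$, and let $Z$ be the product over $s'>s$. Options (a) and (b) together contribute
\[
WZ\cdot[s\text{ never fires from $t$ on}].
\]
Option (c) contributes $Z$ if $s$ has a last firing $t'\ge t$ and $w$ does not fire from $t$ to $t'$, and contributes $0$ otherwise. Option (d) cancels this contribution exactly when $w$ fires after $t'$. Together they contribute
\[
WZ\cdot[s\text{ has a last firing $t'\ge t$}].
\]
Adding the two expressions proves the claim. From the start, the signed count is thus $1$ if there are finitely many mismatches, and $0$ otherwise.

The program is an automaton of polynomial size. A state records the stage, the option and its phase, at most two coordinates, and the sign. Stages with option (a) are skipped. Each transition tests at most two bits of $z_t$. To run it on rounds, guess the transition for time $t$ when round $t$ begins, and check it by the end of round $t+1$. This preserves the number of accepting runs.

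Finally, check all rounds with $\R$. Let one automaton accept the runs of positive sign and the other those of negative sign. Their counts agree on all words iff the machine rejects.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Prophecies and Certificates}

Not every instance has few witnesses, but every true instance has a proof that selects a unique one. Call a B\"uchi automaton $\mathcal{W}$ over $S^\ell\times S^{\ell'}$ a \emph{certificate} for $(\TS,\varphi)$ if
\begin{enumerate}
\item every word it accepts consists of a tuple of paths and a witness for it;
\item its projection to $S^\ell$ is unambiguous; and
\item this projection accepts every tuple of paths.
\end{enumerate}

\begin{corollary}
We have $\TS\models\varphi$ iff a certificate exists. For fixed $\varphi$, a proposed certificate can be checked in $\NLL$.
\end{corollary}

\begin{proof}
Conditions 1 and 3 imply $\TS\models\varphi$. Conversely, if $\TS\models\varphi$, the completeness theorem of \cite{BF} provides finitely many $\omega$-regular prophecies and a finite-state strategy that produces a witness from the universal paths and the true prophecy values. The graph of this function is $\omega$-regular, so an unambiguous automaton accepts it \cite{Arnold}. Since it is the graph of a function, the projection is unambiguous too.

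Conditions 1 and 2 are emptiness checks on products, and so are in $\mathsf{NL}$. Condition 3 is covered by Theorem~\ref{thm:d}.
\end{proof}

A certificate may guess the future and verify its guesses along the run. Checking it requires neither complementing nor determinizing it.

\subsection{Future Work}

When $d$ grows with the input, our bounds on time and counterexample length are tight, but our space bounds are not. The reduction encodes $d\log^2n$ bits, while the linear test uses $d^2\log^2n$. We have also not implemented the algorithm. Enumerating all sets of pins is wasteful, and it would be interesting to select them from failed proof attempts, as proposed for prophecies in \cite{BF}.

\section{Conclusion}

Inclusion in boundedly ambiguous B\"uchi automata is $\NLL$-complete. Logarithmically many runs suffice to locate a counterexample, and unambiguous automata can encode that much information. For $\forall^*\exists^*$ hyperproperties with few witnesses, this gives the exact complexity of model checking in the size of the system, and the combined complexity is that of LTL.

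\begin{thebibliography}{99}
\bibitem{CS} M.~R. Clarkson and F.~B. Schneider, ``Hyperproperties,'' in \emph{CSF}, 2008.
\bibitem{HyperLTL} M.~R. Clarkson, B.~Finkbeiner, M.~Koleini, K.~K. Micinski, M.~N. Rabe, and C.~S\'anchez, ``Temporal logics for hyperproperties,'' in \emph{POST}, 2014.
\bibitem{FRS} B.~Finkbeiner, M.~N. Rabe, and C.~S\'anchez, ``Algorithms for model checking HyperLTL and HyperCTL$^*$,'' in \emph{CAV}, 2015.
\bibitem{Rabe} M.~N. Rabe, ``A temporal logic approach to information-flow control,'' Ph.D. thesis, Saarland University, 2016.
\bibitem{Coenen} N.~Coenen, B.~Finkbeiner, C.~S\'anchez, and L.~Tentrup, ``Verifying hyperliveness,'' in \emph{CAV}, 2019.
\bibitem{BF} R.~Beutner and B.~Finkbeiner, ``Prophecy variables for hyperproperty verification,'' in \emph{CSF}, 2022.
\bibitem{SH} R.~E. Stearns and H.~B. Hunt III, ``On the equivalence and containment problems for unambiguous regular expressions, regular grammars and finite automata,'' \emph{SIAM J. Comput.}, vol.~14, 1985.
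\bibitem{BKKMW} C.~Baier, S.~Kiefer, J.~Klein, D.~M\"uller, and J.~Worrell, ``Markov chains and unambiguous automata,'' \emph{J. Comput. Syst. Sci.}, 2023. arXiv:1605.00950.
\bibitem{LP} C.~L\"oding and A.~Pirogov, ``On finitely ambiguous B\"uchi automata,'' in \emph{DLT}, 2018. arXiv:1809.09415.
\bibitem{BKS} C.~Baier, S.~Kl\"uppelholz, and T.~Spork, ``Probabilistic model checking via families of deterministic and unambiguous finite automata,'' arXiv:2606.21976, 2026.
\bibitem{Sch} M.~P. Sch\"utzenberger, ``On the definition of a family of automata,'' \emph{Inf. Control}, vol.~4, 1961.
\bibitem{Tzeng} W.-G. Tzeng, ``On path equivalence of nondeterministic finite automata,'' \emph{Inf. Process. Lett.}, vol.~58, 1996.
\bibitem{AutoHyper} R.~Beutner and B.~Finkbeiner, ``AutoHyper: Explicit-state model checking for HyperLTL,'' in \emph{TACAS}, 2023.
\bibitem{WZ} S.~Winter and M.~Zimmermann, ``Prophecies all the way: Game-based model-checking for HyperQPTL beyond $\forall^*\exists^*$,'' arXiv:2504.08575, 2025.
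\bibitem{FHT} B.~Finkbeiner, C.~Hahn, and H.~Torfah, ``Model checking quantitative hyperproperties,'' in \emph{CAV}, 2018.
\bibitem{BL} N.~Bousquet and C.~L\"oding, ``Equivalence and inclusion problem for strongly unambiguous B\"uchi automata,'' in \emph{LATA}, 2010.
\bibitem{IL} D.~Isaak and C.~L\"oding, ``Efficient inclusion testing for simple classes of unambiguous $\omega$-automata,'' \emph{Inf. Process. Lett.}, vol.~112, 2012.
\bibitem{KM} S.~Kiefer and C.~Mascle, ``On nonnegative integer matrices and short killing words,'' \emph{SIAM J. Discrete Math.}, 2021. arXiv:1808.00940.
\bibitem{MV} N.~Megiddo and U.~Vishkin, ``On finding a minimum dominating set in a tournament,'' \emph{Theor. Comput. Sci.}, vol.~61, 1988.
\bibitem{Yan} M.~Yannakakis, ``Expressing combinatorial optimization problems by linear programs,'' \emph{J. Comput. Syst. Sci.}, vol.~43, 1991.
\bibitem{Clarkson} K.~L. Clarkson, ``Las Vegas algorithms for linear and integer programming when the dimension is small,'' \emph{J. ACM}, vol.~42, 1995.
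\bibitem{Nied} H.~Niederreiter, ``Point sets and sequences with small discrepancy,'' \emph{Monatsh. Math.}, vol.~104, 1987.
\bibitem{AGHP} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta, ``Simple constructions of almost $k$-wise independent random variables,'' \emph{Random Struct. Algorithms}, vol.~3, 1992.
\bibitem{STV} T.~Schwentick, D.~Th\'erien, and H.~Vollmer, ``Partially-ordered two-way automata: A new characterization of DA,'' in \emph{DLT}, 2001.
\bibitem{Imm} N.~Immerman, ``Nondeterministic space is closed under complementation,'' \emph{SIAM J. Comput.}, vol.~17, 1988.
\bibitem{Sze} R.~Szelepcs\'enyi, ``The method of forced enumeration for nondeterministic automata,'' \emph{Acta Inf.}, vol.~26, 1988.
\bibitem{IMR} O.~H. Ibarra, S.~Moran, and L.~E. Rosier, ``A note on the parallel complexity of computing the rank of order $n$ matrices,'' \emph{Inf. Process. Lett.}, vol.~11, 1980.
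\bibitem{Cook} S.~A. Cook, ``A taxonomy of problems with fast parallel algorithms,'' \emph{Inf. Control}, vol.~64, 1985.
\bibitem{Bor} A.~Borodin, ``On relating time and space to size and depth,'' \emph{SIAM J. Comput.}, vol.~6, 1977.
\bibitem{IP} R.~Impagliazzo and R.~Paturi, ``On the complexity of $k$-SAT,'' \emph{J. Comput. Syst. Sci.}, vol.~62, 2001.
\bibitem{VW} M.~Y. Vardi and P.~Wolper, ``An automata-theoretic approach to automatic program verification,'' in \emph{LICS}, 1986.
\bibitem{SC} A.~P. Sistla and E.~M. Clarke, ``The complexity of propositional linear temporal logics,'' \emph{J. ACM}, vol.~32, 1985.
\bibitem{Arnold} A.~Arnold, ``Rational $\omega$-languages are non-ambiguous,'' \emph{Theor. Comput. Sci.}, vol.~26, 1983.
\end{thebibliography}

\end{document}
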